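\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Generic zero exponents in class $C^r$, $2\le r<3$]
{Generic zero Lyapunov exponents for area-preserving diffeomorphisms
of class $C^r$, $2\le r<3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $2\le r<3$. We prove that a $C^r$-generic area-preserving
diffeomorphism of a closed surface has zero Lyapunov exponents at almost
every point of each homoclinic class in which a small perturbation can
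create a tangency. This reduces the Ma\~n\'e--Bochi dichotomy in class
$C^r$ to the hyperbolicity of classes free of tangencies. It also shows
that the metric entropy is $C^r$-discontinuous at the standard map, for
every large parameter.
\end{abstract}

\maketitle
\tableofcontents

{\small\noindent\emph{MSC2020:} primary 37D25, 37C20; secondary 37C29, 37E30.\\
\emph{Keywords:} Lyapunov exponent; homoclinic tangency; standard map.}

\section{Introduction}

Let $M$ be a closed, connected, oriented Riemannian surface whose area form
$\omega$ defines a probability measure $\mu$. We write $\Diff^r_\mu(M)$ for
the $C^r$ closure of the set of smooth diffeomorphisms preserving $\omega$.
It is a Baire space, and for $r=2$ it contains all $C^2$ diffeomorphisms
preserving $\omega$ \cite{Ze}. The upper Lyapunov exponent
$$\lambda_f(z)=\lim_{n\to+\infty}\frac1n\log\|Df^n_z\|$$
exists almost everywhere. For $r>1$ its integral is the metric entropy
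$h_\mu(f)$, by Pesin's formula.

Ma\~n\'e announced \cite{Ma}, and Bochi proved \cite{Bo}, that a
$C^1$-generic area-preserving diffeomorphism is Anosov or satisfies
$\lambda_f=0$ almost everywhere. Bessa, Carvalho and Rodrigues \cite{BCR}
extended this dichotomy to reversible maps, with the Chirikov--Taylor
standard map as a motivating example. Whether anything of the kind survives
in higher regularity is a basic question. A local form of it was asked by
Herman \cite{He}, and it is discussed in \cite[Section 1.7]{BT}.

Recent results point towards positive exponents. Berger and Turaev \cite{BT}
obtained positive entropy by $C^\infty$-small perturbations of any map with a
non-hyperbolic periodic point. The standard map
$$f_k(x,y)=(2x-y+k\sin 2\pi x,\ x)$$
has positive entropy for all large $k$ by a preprint of OpenAI \cite{OA}, and
Slijep\v{c}evi\'c \cite{Sl} proved that $h_\mu(f_k)=\log k+O(1)$. We show
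that the phenomenon found by Ma\~n\'e and Bochi nevertheless persists in
class $C^2$, and in fact in every class below $C^3$.

Let $p$ be a hyperbolic periodic point (a \emph{saddle}) of
$f\in\Diff^r_\mu(M)$, with orbit $\cO$. Its \emph{homoclinic class} $H(p)$ is
the closure of the set of transverse intersections of $W^s(\cO)$ and
$W^u(\cO)$. We call $p$ \emph{wild} if every neighborhood of $f$ in
$\Diff^r_\mu(M)$ contains a map for which the continuation of $\cO$ has a
homoclinic tangency. Otherwise $p$ is \emph{tame}.

\begin{maintheorem}\label{A}
Let $2\le r<3$. There is a residual set $\mathscr R\subset\Diff^r_\mu(M)$
such that, for every $f\in\mathscr R$ and every wild saddle $p$ of $f$, we
have $\lambda_f=0$ at Lebesgue almost every point of $H(p)$.
\end{maintheorem}

Open sets of maps with a wild saddle accumulate on every smooth map with a
homoclinic tangency \cite{Du2}. For large $k$, the standard map itself lies
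in such an open set \cite{Du}.

\begin{maincorollary}\label{C1}
There is $\delta>0$ such that the following holds for $2\le r<3$ and all
large $k$. A generic $g$ in a neighborhood of $f_k$ in
$\Diff^r_\mu(\mathbb T^2)$ has zero exponents almost everywhere on the
homoclinic class of Duarte's basic set, and
$$h_\mu(g)\le(1-\delta)\log k .$$
In particular, the metric entropy is $C^r$-discontinuous at $f_k$.
\end{maincorollary}

For $f_k$ itself, this homoclinic class is the chaotic sea: by \cite{Sl} and
\cite{Ob}, it contains a set of area $1-O(1/\log k)$ on which the exponent
exceeds $(1-\delta)\log k$.

\begin{maincorollary}\label{C2}
Let $2\le r<3$ and $f\in\mathscr R$. Almost every point with $\lambda_f>0$
lies in the homoclinic class of a tame saddle. If all such classes are
uniformly hyperbolic, then $f$ is Anosov or $\lambda_f=0$ almost everywhere.
\end{maincorollary}

Theorem \ref{A} falls short of the full dichotomy in class $C^r$. What is
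missing is that tame classes are generically hyperbolic. This is a
conservative form of Palis' conjecture \cite{Pa}; it makes no reference to
Lebesgue measure, and we do not prove it. Our perturbations are not
reversible, so we make no claim about the subspace studied in \cite{BCR}.
Finally, we expect the bound $r<3$ to be optimal, but we do not prove this
either.

\section{Framework}

As in \cite{Ma,Bo}, exponents are lowered by sending unstable directions onto
stable ones. In \cite{Bo} this is done by rotations on very small discs. A
rotation of angle $\alpha$ on a disc of radius $h$ has $C^r$ size
$\alpha h^{1-r}$, so that method is confined to $r=1$.

We use a single square $D$ of small side $\rho$, placed near a degenerate
homoclinic tangency. On Pesin blocks the stable and unstable directions
extend to line fields of class $C^\beta$, for any $\beta<2$
(Section \ref{prel}). The same exponent occurs for Anosov systems, where it
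cannot be improved in general \cite{HK}. We arrange that the two fields
nearly agree to first order at the center of $D$. A correction at scale $h$
then involves an angle $h^\beta$ and costs $h^{\beta+1-r}$, which is summable
over all scales when $r<\beta+1$. This is the origin of the number $3$. The
corrections match the two directions on most of $D$ (Section \ref{local}).
The construction is in the spirit of Alberti's Lusin theorem for gradients
\cite{Al}.

Most orbits leaving $D$ need a time of order $\rho^{-2}$ to come back. So the
cancellation produced in $D$ affects a set whose area does not tend to zero
with $\rho$ (Section \ref{main}). This is impossible near a generic map,
where the exponents converge uniformly.

Throughout, we fix $2\le r<3$ and $\beta$ with $r-1<\beta<2$.

\section{Preliminaries}\label{prel}

\subsection{The integrated exponent}

Put $\varphi^g_n=\frac1n\log\|Dg^n\|\ge0$, and let $\|\cdot\|_2$ be the norm
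of $L^2(\mu)$. By submultiplicativity, the conditional expectation of
$\varphi_n^g$ on the $g$-invariant sets is at least $\lambda_g$. Hence
$$\mathscr L(g):=\|\lambda_g\|_2=\inf_n\|\varphi^g_n\|_2$$
is upper semicontinuous. \emph{We define $\mathscr R$ as the set of
continuity points of $\mathscr L$ in $\Diff^r_\mu(M)$.} It is residual. A
similar use of the $L^2$ norm, for Birkhoff averages, appears in \cite{AB}.

\begin{lemma}\label{unif}
Let $f\in\mathscr R$ and $\tau>0$. There are $n_0$ and a neighborhood
$\mathscr U$ of $f$ such that, for $g\in\mathscr U$ and all $z$ outside a set
of area less than $\tau$,
$$\Big|\frac1n\log\|Dg^{\pm n}_z\|-\lambda_f(z)\Big|<\tau
\qquad\text{for all }n\ge n_0 .$$
\end{lemma}

\begin{proof}
Given $\delta>0$, choose $m$ with
$\|\varphi^f_m\|_2^2<\mathscr L(f)^2+\delta^2$. For $g$ near $f$ the same
inequality holds with $g$ in place of $f$. Since
$\int\varphi^g_m\lambda_g\ge\int\lambda_g^2$, the function
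$u=|\varphi^g_m-\lambda_g|$ satisfies $\|u\|_2<\delta$. In particular
$\|\lambda_g-\lambda_f\|_2<3\delta$ for $g$ near $f$. Cutting an orbit into
pieces of length $m$, and averaging over the $m$ ways of doing so, gives
\begin{equation}\label{upper}
\log\|Dg^n_z\|\le n\lambda_g(z)+\sum_{j<n}u(g^jz)+B,
\end{equation}
where $B$ is independent of $g$, $n$ and $z$. By the maximal ergodic
inequality, all the averages $\frac1n\sum_{j<n}u\circ g^j$ are at most
$\tau/4$ outside a set of area $4\delta/\tau$.

For the lower bound, let $E$ be the set of $z$ such that
$\log\|Dg^n_z\|<n(\lambda_g(z)-\tau/2)$ for some $n\in[n_0,n_1]$. Follow an
orbit for a time $T$. At the first visit to $E$, mark a block of the
corresponding length $n$, and resume at the end of that block. There are at
most $T/n_0$ complete blocks, and they cover all visits to $E$ except
possibly in the last $n_1$ steps. Applying \eqref{upper} between the blocks,
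we get
$$\log\|Dg^T_z\|\le T\lambda_g(z)-\frac\tau2\sum_{j<T}1_E(g^jz)
+\sum_{j<T}u(g^jz)+\frac{BT}{n_0}+O(n_1).$$
Integrate, divide by $T$ and let $T\to\infty$. This gives
$\frac\tau2\mu(E)\le\delta+B/n_0$, for every $n_1$.

The same arguments apply to $g^{-1}$, because $\lambda_{g^{-1}}=\lambda_g$
and $\varphi_m^{g^{-1}}=\varphi^g_m\circ g^{-m}$. It remains to take $\delta$
small and then $n_0$ large.
\end{proof}

\subsection{Pesin blocks}

Fix $\lambda>0$. For $\eps,C>0$, consider the compact sets
$$P^\pm_g(\eps,C)=\big\{z:\ \big|\log\|Dg^{\pm n}_z\|-\lambda n\big|
\le\eps n+C\ \text{ for all }n\ge0\big\}.$$
In this section $\eps$ is small in terms of $\lambda$ and $\beta$, and
$O(\eps)$ is bounded by a universal multiple of $\eps$. Unless stated
otherwise, $C'$ depends only on $\lambda,\eps,C$ and a bound for the $C^2$
norm of $g$. We discuss $P^+$ and the stable direction $E^s$; the case of
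$P^-$ and $E^u$ is symmetric.

\begin{lemma}\label{linear}
If $z$ satisfies the inequalities defining $P^+_g(\eps,C)$ up to time $n$,
then
\begin{equation}\label{temp}
\|Dg^{n-j}_{g^jz}\|\le C'e^{\lambda(n-j)+4\eps n}\qquad(0\le j\le n).
\end{equation}
If $z\in P^+_g(\eps,C)$, the most contracted directions of $Dg^n_z$ converge
to a line $E^s(z)$, whose unit vectors $e$ satisfy
\begin{equation}\label{contr}
|Dg^n_ze|\le C'e^{-(\lambda-3\eps)n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A_j=Dg^j_z$ and let $e_j$ be a most contracted unit vector. We have
$\|A_j\|\sin\angle(e_j,e_{j+1})\le|A_je_{j+1}|\le C'\|A_j\|^{-1}$. So
$\angle(e_j,e_n)\le C'e^{-2(\lambda-\eps)j}$ for $j\le n$. Both claims now
follow from
$$|A_nv|\le\|A_n\|^{-1}+\|A_n\|\angle(v,e_n)\quad(|v|=1),\qquad
\|A_nA_j^{-1}\|\le\frac{\|A_n\|}{\|A_j\|}+\|A_j\|\,|A_ne_j|.\qedhere$$
\end{proof}

\begin{lemma}\label{curves}
There are a universal constant $c\ge1$, and constants $\ell_0>0$ and
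$C_1\ge C$ with the same dependence as $C'$, such that each
$z\in P^+_g(\eps,C)$ is the midpoint of a $C^1$ arc of length $2\ell_0$ which
is contained in $P^+_g(c\eps,C_1)$ and is everywhere tangent to $E^s$.
\end{lemma}

\begin{proof}
By \eqref{contr} and preservation of area, unit vectors in $E^s(z)$ and in
$E^s(z)^\perp$ have $n$-th images of lengths $e^{(-\lambda+O(\eps))n}$ and
$e^{(\lambda+O(\eps))n}$, which make an angle at least $e^{-4\eps n}$. These
estimates hold up to factors $C'$. They are the hypotheses of Pesin's local
stable manifold theorem \cite[Chapter 7]{BP}. That theorem gives an arc of
uniform size through $z$ on which $g^n$ multiplies lengths by at most
$C'e^{-(\lambda-O(\eps))n}$.

Let $y$ be a point of this arc. Preservation of area gives
$\|Dg^n_y\|\ge e^{(\lambda-O(\eps))n}/C'$. For the upper bound we write, in
local charts,
$$Dg^n_y-Dg^n_z=\sum_{j<n}Dg^{n-j-1}_{g^{j+1}z}\,
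(Dg_{g^jy}-Dg_{g^jz})\,Dg^j_y .$$
By \eqref{temp}, the numbers $b_n=e^{-(\lambda+4\eps)n}\|Dg^n_y\|$ satisfy
$b_n\le C'+C'\sum_{j<n}e^{-\lambda j/2}b_j$, so they are bounded. Thus
$y\in P^+_g(c\eps,C_1)$. The tangent line at $y$ is contracted, so it is
$E^s(y)$.
\end{proof}

\subsection{Regularity of the stable direction}

\begin{lemma}\label{field}
Let $f\in\Diff^2_\mu(M)$ and $z_0\in P^+_f(\eps,C)$. There is a neighborhood
$U$ of $z_0$ on which every $g$ that is $C^2$-close to $f$ has a $C^1$ line
field $e^s_g$ such that:
\begin{enumerate}
\item[(a)] $e^s_g=E^s$ on $U\cap P^+_g(\eps,C)$;
\item[(b)] $g\mapsto e^s_g$ is continuous from the $C^2$ to the $C^1$ topology;
\item[(c)] if $g$ is smooth, then $e^s_g$ is of class $C^\beta$, with norm
bounded in terms of $f,\lambda,\eps,C$ and the $C^3$ norm of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth oriented orthonormal frame on a disc around $z_0$, and take any
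such frame near $g^nz$. In complex notation,
$Dg^n_z\zeta=p_n\zeta+q_n\bar\zeta$, with $|p_n|^2-|q_n|^2=1$ and
$|p_n|\le\|Dg^n_z\|\le2|p_n|$. The functions $|p_n|$ and $\nu_n=q_n/p_n$ do
not depend on the second frame. When $\nu_n\ne0$, the most contracted
direction is $\{\zeta:|\nu_n|\zeta+\nu_n\bar\zeta=0\}$. If $q$ denotes the
antilinear coefficient of $Dg$ at $g^nz$, composition of linear maps gives
$$\nu_{n+1}-\nu_n=\frac{q}{p_np_{n+1}} .$$
Let $\theta$ be a smooth function equal to $1$ on $[-1,1]$ and supported in
$[-2,2]$. Put
$$\theta_n=\prod_{j\le n}\theta\Big(\frac{\log|p_j|-\lambda j}{\eps j+C+1}\Big),
\qquad u_n=\theta_n\,(\nu_{n+1}-\nu_n).$$
On $P^+_g(\eps,C)$ every $\theta_n$ equals $1$. On the support of $\theta_n$,
the inequalities defining $P^+_g(2\eps,2C+3)$ hold up to time $n$.

For $k\ge2$, the chain rule writes $D^kg^j$ as a sum over $i<j$ of terms of
the following kind: $Dg^{j-i-1}$, applied to a derivative of $g$, applied to
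derivatives of $g^i$ whose orders are less than $k$ and add up to $k$. By
\eqref{temp} and induction on $k$, on the support of $\theta_n$,
$$\|D^kg^j\|\le C'e^{(k\lambda+O(\eps))j}\qquad(1\le k\le3,\ j\le n+1).$$
Here $C'$ involves the $C^3$ norm of $g$ only when $k=3$. Since
$|p_j|\ge e^{(\lambda-2\eps)j}/C'$, the $k$-th derivatives of $\log p_j$, of
$q$ and of $\theta_n$ are at most $C'e^{(k\lambda+O(\eps))n}$ for $k=1,2$.
Therefore
$$\|u_n\|_{C^k}\le C'e^{((k-2)\lambda+O(\eps))n}\qquad(k=0,1,2),$$
and the $C^3$ norm of $g$ enters only for $k=2$.

So $\nu=\sum_{n\ge0} u_n$ converges in $C^1$, uniformly in $g$, and depends
continuously on $g$. If $g$ is smooth, interpolation gives
$\|u_n\|_{C^\beta}\le C'e^{((\beta-2)\lambda+O(\eps))n}$, which is summable.
On $P_g^+(\eps,C)$ we have $\nu=\lim\nu_n$ and $|\nu|=1$. Hence $|\nu|>1/2$
on a fixed neighborhood $U$ of $z_0$ when $g$ is near $f$. There we set
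$e^s_g=\{\zeta:|\nu|\zeta+\nu\bar\zeta=0\}$.
\end{proof}

\section{Homoclinic classes with positive exponents}\label{classes}

In this section $p$ is a saddle of $f$, with period $m$ and orbit $\cO$, and
$\lambda_f>0$ on a subset of $H(p)$ of positive area. Fix $\lambda>0$ such
that $\{z\in H(p):|\lambda_f(z)-\lambda|<\eps\}$ has positive area for every
$\eps>0$.

For $g$ near $f$, let $p_g$ and $\cO_g$ be the continuations, and let
$\sigma=\sigma_g$ be the expanding eigenvalue of $Dg^m$ at $p_g$. Fix a small
$R>0$. The local invariant manifolds of $p_g$ have linearizing
parametrizations $\gamma^u_g,\gamma^s_g:[-R,R]\to M$, with
$$g^m\gamma^u_g(x)=\gamma^u_g(\sigma x),\qquad
g^m\gamma^s_g(y)=\gamma^s_g(y/\sigma).$$
We normalize them by $|\dot\gamma^u_g(0)|=1$ and
$\omega(\dot\gamma^u_g(0),\dot\gamma^s_g(0))=1$. They depend continuously on
$g$ in the $C^1$ topology.

The next lemma uses the familiar combination of Pesin rectangles and Sard's
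theorem; compare \cite{BCS}.

\begin{lemma}\label{density}
For every small $\eps>0$ there are $C$ and a point $x_*$, as close to $0$ as
we wish, such that $a=\gamma^u_f(x_*)$ is a Lebesgue density point of
$P^+_f(\eps,C)$ and $E^s(a)$ is transverse to $\gamma^u_f$. The symmetric
statement holds for $P^-_f$ and a point $\gamma^s_f(y_*)$.
\end{lemma}

\begin{proof}
By Oseledets' theorem, for some $C_0$ there is a compact set
$K\subset H(p)\setminus\cO$ of positive area, contained in both blocks
$P^\pm_f(\eps/c,C_0)$, on which $E^s\ne E^u$. Let $z$ be a density point of
$K$, and let $C$ be the constant $C_1$ given by Lemma \ref{curves}.

Lemma \ref{field} provides transverse $C^1$ fields $e^s_f,e^u_f$ near $z$,
associated with $P^\pm_f(\eps,C)$. Their first integrals $t,s$ form $C^1$
coordinates, centered at $z$, on a small square $Q$ disjoint from $\cO$. Put
$T=t(K\cap Q)$ and $S=s(K\cap Q)$. Then $0$ is a density point of both sets.
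By Lemma \ref{curves}, the segments $\{t=t_0\}$ with $t_0\in T$ lie in
$P^+_f(\eps,C)$, and the segments $\{s=s_0\}$ with $s_0\in S$ are contracted
in the past.

A segment of the second kind that meets $W^u(\cO)$ is contained in it, and
$W^u(\cO)$ has zero area. So we can find $s_-<0<s_+$ in $S$ whose segments
miss $W^u(\cO)$. Let $Q'=[-t_1,t_1]\times[s_-,s_+]$ lie in the interior of
$Q$. Points of $W^u(\cO)$ accumulate on $z$, and each of them is joined to
$\cO$ by an arc of $W^u(\cO)$. Such an arc must leave $Q'$ through a side
$t=\pm t_1$.

Hence there is an arc of $W^u(\cO)\cap Q'$ on which the values of $t$ cover a
subset of $T$ of positive measure. By Sard's theorem in dimension one, some
regular value is a density point of $T$. A corresponding point of the arc is
a density point of $P^+_f(\eps,C)$ at which $E^s$ is transverse to
$W^u(\cO)$. These properties pass to backward iterates, with a larger $C$.
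\end{proof}

Put $\eps_*=2c\eps$. We now fix $\eps$ so small that $\eps_*<\lambda/20$ and
the results of Section \ref{prel} apply with $\eps_*$.

\begin{lemma}\label{leaves}
Assume that $f\in\mathscr R$, and let $\eta>0$. There are
$C_*,\ell,\delta_0>0$, an arbitrarily short interval $J^u$ centered at $x_*$,
and a neighborhood $\mathscr U_0$ of $f$, such that the following holds for
$g\in\mathscr U_0$.
\begin{enumerate}
\item[(a)] Let $e^s_g$ be the field associated with $P^+_g(\eps_*,C_*)$ near
$a$. Its integral arcs of length $2\ell$ centered at the points
$\gamma^u_f(x)$, $x\in 2J^u$, form a $C^1$ flow box. This box has uniform
$C^1$ bounds and is uniformly transverse to $\gamma^u_f$.
\item[(b)] Call one of these arcs a \emph{good stable leaf} if it is
contained in $P^+_g(\eps_*,C_*)$ and misses $W^s(\cO_g)$. Let $\Gamma$ be a
curve defined on a subinterval of $J^u$ and $\delta_0$-close to $\gamma^u_f$
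in $C^1$. Then $\Gamma(x)$ lies on a good stable leaf, except for a set of
$x$ of measure at most $\eta|J^u|$.
\end{enumerate}
The symmetric statement holds for \emph{good unstable leaves}, along an
interval $J^s$ centered at $y_*$.
\end{lemma}

Here $2J^u$ is the concentric interval of twice the length.

\begin{proof}
Let $\ell_0$ and $C_*=C_1$ be given by Lemma \ref{curves} for
$P^+_g(2\eps,C+1)$, uniformly for $g$ near $f$. Take $\ell<\ell_0/2$ small.
Lemma \ref{field} gives (a), with a parametrization $\Theta_g(x,t)$ of the
flow box which converges to $\Theta_f$ in $C^1$ as $g\to f$.

Almost everywhere on $P=P^+_f(\eps,C)$ we have $|\lambda_f-\lambda|\le\eps$.
Use Lemma \ref{unif} for large times, and continuity for the finitely many
remaining ones. This gives
$$\mu\big(P\setminus P^+_g(2\eps,C+1)\big)\to0\qquad\text{as }g\to f .$$
Fix $\eta'>0$. Since $a$ is a density point of $P$, for $J^u$ short and $g$
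near $f$ the block $P^+_g(2\eps,C+1)$ covers
$\Theta_g(2J^u\times[-|J^u|,|J^u|])$ up to area $\eta'|J^u|^2$. A leaf that
meets this block is contained in $P^+_g(\eps_*,C_*)$. By Fubini's theorem,
the other leaves correspond to a set of $x$ of measure $O(\eta'|J^u|)$.

A leaf contained in $P^+_g(\eps_*,C_*)$ that meets $W^s(\cO_g)$ lies inside
it, so such leaves form a null family. Finally, the map sending $x$ to the
parameter of the leaf through $\Gamma(x)$ is $C^1$-close to the identity.
Taking $\eta'$ small gives (b).
\end{proof}

\section{Local perturbations}\label{local}

In the plane, the Hamiltonian vector field of $H$ is $(-H_y,H_x)$. We
identify a line field with its angle function.

\begin{lemma}\label{jets}
Let $X,Y$ be $C^1$ line fields near the origin, with $|DX(0)|\le B$ and
$X(0)$ horizontal. Put $\alpha_0=|X(0)-Y(0)|$ and
$\alpha_1=\alpha_0+|DX(0)-DY(0)|$, and assume $\alpha_1\le1$. There are
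Hamiltonians
$$H_1=\tfrac12a_1x^2y,\qquad H_2=\tfrac12a_0x^2+\tfrac16a_2x^3,$$
with $|a_0|\le C(B)\alpha_0$ and $|a_1|+|a_2|\le C(B)\alpha_1$, such that the
time-one map of $H_1$, followed by that of $H_2$, sends $X$ to a field with
the same $1$-jet as $Y$ at the origin.
\end{lemma}

\begin{proof}
Write the $1$-jets of the slopes of $X$ and $Y$ as $ux+vy$ and
$a_0+u'x+v'y$. The two time-one maps are
$$\big(x/(1+\tfrac12a_1x),\ y(1+\tfrac12a_1x)^2\big)\qquad\text{and}\qquad
\big(x,\ y+a_0x+\tfrac12a_2x^2\big).$$
The first turns $ux+vy$ into $ux+(v+a_1)y$. The second turns this into
$a_0+(u+a_2)x+(v+a_1)(y-a_0x)$. Take $a_1=v'-v$ and $a_2=u'-u+a_0v'$.
\end{proof}

\subsection{First perturbation lemma: a degenerate tangency}

We quote the following theorem of Gonchenko, Turaev and Shilnikov.

\begin{theorem}[\cite{GST}]\label{gst}
If a saddle orbit of a smooth area-preserving surface diffeomorphism has a
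homoclinic tangency, then arbitrarily small smooth area-preserving
perturbations give this orbit homoclinic tangencies of arbitrarily high
order.
\end{theorem}

Say that a smooth map $g$ is \emph{linear at $p_g$} if, in some smooth
area-preserving chart around $p_g$, the map $g^m$ is
$L(x,y)=(\sigma x,y/\sigma)$. A \emph{transition} is the expression
$\Phi=(\Phi_1,\Phi_2)$, in this chart, of an iterate of $g$ that sends a
point $(x_0,0)$ to a point $(0,y_0)$, with $x_0y_0\neq0$. We call it
\emph{flat} if
$$\Phi_1=\partial_x\Phi_1=\partial_{xx}\Phi_1=\partial_{xy}\Phi_1=0
\qquad\text{at }(x_0,0).$$
Equivalently, the pullback of the vertical line field by $\Phi$ has the same
$1$-jet at $(x_0,0)$ as the horizontal field. Flatness is unchanged when
$\Phi$ is composed on either side with powers of $L$.

\begin{lemma}\label{flat}
If $p$ is a wild saddle of $f$, then every neighborhood of $f$ in
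$\Diff^r_\mu(M)$ contains a smooth map $g$ which is linear at $p_g$ and has a
flat transition.
\end{lemma}

\begin{proof}
\emph{Step 1: an arc of homoclinic points.} Take a nearby map with a
tangency, and approximate it by a smooth one. A small local translation and
rotation restores the tangency. By Theorem \ref{gst}, we may assume that in
local area-preserving coordinates the stable and unstable arcs are $y=0$ and
$y=u(x)$, with $u(x)=O(x^4)$. Cut off the Hamiltonian $-\int_0^xu$ at a small
scale $\delta$. Its time-one map is $O(\delta)$-close to the identity in
$C^3$. Composing with it makes the two arcs coincide near the origin.

\emph{Step 2: linearization.} By the area-preserving Sternberg theorem
\cite{BLW}, in a smooth chart $g^m$ is $L$ composed with the time-one map of
a Hamiltonian $K(xy)=O((xy)^2)$. Compose $g$ with the time-one map of $-K$,
cut off at a small scale $\delta$. This perturbation has $C^r$ size
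$O(\delta^{3-r})$ and fixes both axes pointwise. So it keeps the homoclinic
arc, and the new map is linear at $p_g$.

We now have a transition $\Phi$, defined near a short interval $I$ of the
$x$-axis, with $\Phi_1(x,y)=yB(x,y)$. Write $B(x)=B(x,0)$ and
$v(x)=\Phi_2(x,0)$. Preservation of area gives $Bv'=-1$.

\emph{Step 3: a double passage.} We use a rescaling of the kind found in
\cite{GST,BT}. Pick $x_1\ne x_2$ in the interior of $I$ and put
$w=\sigma^{-n}$. Precompose $g$ with a Hamiltonian map supported in fixed
small neighborhoods of $(x_1,0)$ and $(x_2,0)$, and equal near these points
to
$$\psi_1(x,y)=(x,y+w\,a(x)),\qquad\psi_2(x,y)=(x,y+w\,b(x)),$$
respectively. Here
\begin{align*}
B(x)a(x)&=x_2+(x-x_1)+b_3(x-x_1)^2,\\
b(x)&=b_0+b_1(x-x_2)+b_2(x-x_2)^2 .
\end{align*}
For bounded parameters $b_i$, the perturbation tends to the identity in
$C^\infty$ as $n\to\infty$.

The map $\Phi\psi_2L^n\Phi\psi_1$ is an iterate of the perturbed
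diffeomorphism. Let $w\,\xi(x,t)$ be its first coordinate at the point
$(x,wt)$. Since $\Phi_1=yB$, the function $\xi$ extends smoothly to $w=0$,
where
$$\xi=B(u)\,\big(v(x)+b(u)\big),\qquad u=B(x)\,\big(t+a(x)\big).$$
Consider the equations $\xi=\xi_x=\xi_{xt}=\xi_{xx}=0$ at $(x_1,0)$, in the
unknowns $b_0,b_1,b_2,b_3$. For $w=0$ the system is triangular, with diagonal
derivatives
$$B(x_2),\qquad B(x_2),\qquad 2B(x_1)B(x_2),\qquad 2b_1B(x_2).$$
The first two equations give $b_0=-v(x_1)$ and $b_1=-v'(x_1)\ne0$. So the
system has a nondegenerate solution, which persists for small $w$ by the
implicit function theorem.

The perturbed map is still linear in a smaller chart. Composing
$\Phi\psi_2L^n\Phi\psi_1$ with powers of $L$ gives a flat transition in that
chart.
\end{proof}

\subsection{Second perturbation lemma: matching two line fields}

\begin{lemma}\label{lusin}
Given $B\ge1$ and $\eta>0$, there is $C$ such that the following holds for
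all small $\rho$. Let $X,Y$ be line fields on a square $D$ of side $\rho$,
with $C^\beta$ norms at most $B$, such that at the center of $D$
$$|X-Y|\le B\rho^\beta,\qquad|DX-DY|\le B\rho^{\beta-1}.$$
Then, for every $\kappa>0$, there are a smooth area-preserving map $\phi$
supported in $D$ and a set $D'\subset D$ of area at least $(1-\eta)\rho^2$
such that
$$\|\phi-\id\|_{C^r}\le C\rho^{\beta+1-r},\qquad
\angle\big(D\phi_zX(z),Y(\phi z)\big)\le\kappa\quad\text{for }z\in D'.$$
\end{lemma}

The point is that $C$ does not depend on $\kappa$.

\begin{proof}
Put $\delta_j=\delta(j+1)^{-2}$, with $\delta<1/12$ so small that
$\prod(1-4\delta_j)^2\ge1-\eta$. We define families $\mathcal Q_j$ of squares
of side $h_j$, starting from $\mathcal Q_0=\{D\}$. For $Q\in\mathcal Q_j$,
let $Q^\circ$ be the concentric square of side $(1-4\delta_j)h_j$. Cutting
each $Q^\circ$ into four equal squares gives $\mathcal Q_{j+1}$. Thus
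$h_j/3\le h_{j+1}\le h_j/2$.

Let $X_0=X$. We construct maps $\psi_j$, and fields
$X_{j+1}=(\psi_j)_*X_j$, such that for each $Q\in\mathcal Q_j$:
\begin{enumerate}
\item[(i)] the $C^\beta$ norm of $X_j$ on $Q$ is at most some $B_j\le2B$;
\item[(ii)] at the center of $Q$ we have $|X_j-Y|\le27Bh_j^\beta$ and
$|DX_j-DY|\le27Bh_j^{\beta-1}$.
\end{enumerate}
Below, $C$ depends only on $B$, $\beta$ and $r$.

Assume (i) and (ii). Apply Lemma \ref{jets} at the center of each
$Q\in\mathcal Q_j$, in rotated coordinates. The two Hamiltonians have
coefficients $O(h_j^{\beta-1})$, and their $k$-th derivatives on $Q$ are
$O(h_j^{\beta+2-k})$. Multiply them by a cutoff supported in the interior of
$Q$ and equal to $1$ on the concentric square of side $(1-2\delta_j)h_j$,
whose $k$-th derivatives are $O((\delta_jh_j)^{-k})$. Let $\psi_j$ be the
composition of the two time-one maps on each $Q$, and the identity elsewhere.

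If $\rho$ is small, the vector fields have $C^2$ norm at most $1$ for every
$j$. Hence $\|\psi_j-\id\|_{C^k}\le C\delta_j^{-4}h_j^{\beta+1-k}$ for
$0\le k\le3$. By interpolation,
\begin{equation}\label{cost}
\|\psi_j-\id\|_{C^r}\le C\delta_j^{-4}h_j^{\beta+1-r}.
\end{equation}

For small $\rho$ the displacements are much less than $\delta_jh_j$. So on
$Q^\circ$ the map $\psi_j^{-1}$ does not see the cutoff. There it is composed
of the flows of the polynomial Hamiltonians, and is
$O(h_j^{\beta-1})$-close to the identity in $C^3$. It follows that we may
take $B_{j+1}=B_j+Ch_j^{\beta-1}$. Since
$\sum h_j^{\beta-1}=O(\rho^{\beta-1})$, property (i) persists.

The fields $X_{j+1}$ and $Y$ have the same $1$-jet at the center of $Q$. By
Taylor's formula,
\begin{equation}\label{match}
|X_{j+1}-Y|\le3Bh_j^\beta,\qquad|DX_{j+1}-DY|\le3Bh_j^{\beta-1}
\qquad\text{on }Q^\circ .
\end{equation}
This gives (ii) at the next level.

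Let $\phi_j=\psi_{j-1}\circ\dots\circ\psi_0$, with $\phi_0=\id$. As long as
$\|\phi_j-\id\|_{C^r}\le1$, we have
$$\|\phi_{j+1}-\phi_j\|_{C^r}=\|(\psi_j-\id)\circ\phi_j\|_{C^r}
\le C\|\psi_j-\id\|_{C^r}.$$
Summing \eqref{cost} gives
$\|\phi_j-\id\|_{C^r}\le C\delta^{-4}\rho^{\beta+1-r}$ for all $j$. Choose
$j\ge1$ with $3Bh_{j-1}^\beta\le\kappa$. Then $\phi=\phi_j$ and
$D'=\phi^{-1}(\bigcup\mathcal Q_j)$ have the required properties, by
\eqref{match}.
\end{proof}

\section{Proof of Theorem \ref{A}}

The key step is the following proposition.

\begin{proposition}\label{key}
Let $f\in\mathscr R$, and let $p$ be a wild saddle such that $\lambda_f>0$ on
a subset of $H(p)$ of positive area. There are $\lambda,c_0>0$ with the
following property. For every $n_0$ and every neighborhood $\mathscr U$ of
$f$, there are $\tilde g\in\mathscr U$ and a set of area at least $c_0$, each
of whose points $y$ admits $j\ge n_0$ with
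$$\frac1j\log\|D\tilde g^{\,j}_y\|\ge\frac{3\lambda}4,\qquad
\frac1{2j}\log\|D\tilde g^{\,2j}_y\|\le\frac\lambda4 .$$
\end{proposition}

This conclusion contradicts Lemma \ref{unif} with
$\tau<\min\{c_0,\lambda/4\}$. So no $f\in\mathscr R$ has such a saddle, which
is Theorem \ref{A}.

\begin{proof}[Proof of Corollary \ref{C1}]
We use two known facts, valid for large $k$ and for all area-preserving $g$
in a $C^2$ neighborhood of $f_k$.
\begin{itemize}
\item Duarte \cite{Du} constructs a basic set $\Lambda_g$, of topological
entropy $\log k+O(1)$, whose stable and unstable laminations are persistently
tangent.
\item Obata \cite{Ob} shows that, for a universal $\delta>0$, any two ergodic
measures with exponent greater than $(1-\delta)\log k$ are homoclinically
related.
\end{itemize}
The invariant manifolds of a saddle orbit in $\Lambda_g$ are dense in these
laminations, so any saddle $p\in\Lambda_g$ is wild. By Ruelle's inequality,
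the measure of maximal entropy of $\Lambda_g$ has exponent greater than
$(1-\delta)\log k$. Hence every ergodic measure with such an exponent is
supported in $H(p)$ (see \cite[Section 2]{BCS}). By ergodic decomposition,
$\lambda_g\le(1-\delta)\log k$ almost everywhere outside $H(p)$.

For $g\in\mathscr R$, Theorem \ref{A} gives $\lambda_g=0$ almost everywhere
on $H(p)$. Pesin's formula then gives the bound on $h_\mu(g)$. The
discontinuity follows from $h_\mu(f_k)=\log k+O(1)$ \cite{Sl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By Katok's theorem \cite{Ka}, the support of a non-atomic ergodic hyperbolic
measure lies in a homoclinic class. So almost every point with $\lambda_f>0$
lies in one of the countably many classes $H(p)$. By Theorem \ref{A}, the
wild ones contribute a null set. Finally, a uniformly hyperbolic set of
positive area for a $C^2$ area-preserving diffeomorphism is the whole surface
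\cite{BV}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{main}

We keep the notation of Section \ref{classes}. Put $\Sigma=2|\sigma_f|$ and
$\eta=1/(100\Sigma)$. Apply Lemmas \ref{density} and \ref{leaves}, with
$J^u,J^s\subset(-R/\Sigma^2,R/\Sigma^2)$. We may assume that
$\mathscr U\subset\mathscr U_0$ is open, and that for $g\in\mathscr U$ we
have $|\sigma_g|<\Sigma$ and $\gamma^u_g,\gamma^s_g$ are $\delta_0/2$-close
to $\gamma^u_f,\gamma^s_f$.

Take $g\in\mathscr U$ as in Lemma \ref{flat}. From now on $g$ is fixed and a
parameter $\rho$ tends to $0$. The symbols $O(\cdot)$ and $o(1)$, and the
required smallness of $\rho$, may depend on $g$. \emph{The letter $K$ denotes
constants that depend only on $f$ and on the data of Lemma \ref{leaves}, and
not on $\mathscr U$, $g$ or $\rho$.}

\subsection{Construction of the square}

Using the dynamics, extend the linear chart of $g$ to an area-preserving
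chart around the cross $\{xy=0,\ |x|,|y|\le R\}$, in which $g^m=L$. We
normalize it so that the axes are parametrized by $\gamma^u_g$ and
$\gamma^s_g$, and we identify sets in the chart with their images in $M$.
Composing with powers of $L$, we obtain a flat transition $\Phi=g^k$ with
$$R/|\sigma|\le|x_0|<R,\qquad|y_0|<R .$$
Put $b=\partial_y\Phi_1(x_0,0)\ne0$. Choose integers $n,n'$ with
\begin{equation}\label{scales}
\frac{|J^u|}{2\Sigma}\le|b\sigma^n|\rho\le\frac{|J^u|}2,\qquad
\frac{|J^s|}{2\Sigma}\le|\sigma^{n'}|\rho\le\frac{|J^s|}2 .
\end{equation}
The points $z_0=(x_0,\sigma^{-n'}y_*)$ and
$z_1=\Phi^{-1}(\sigma^{-n}x_*,y_0)$ tend to $(x_0,0)$.

By flatness and Lemma \ref{jets}, a small translation followed by two small
Hamiltonian maps sends $z_0$ to $z_1$, and sends the $1$-jet of the
horizontal field to that of the $\Phi$-pullback of the vertical field. Cut
these maps off in a fixed small neighborhood of $(x_0,0)$, and call the
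result $\psi$. Then $\psi\to\id$ in $C^\infty$. Put
$$g_1=g\circ\psi\in\mathscr U,\qquad\Psi=\Phi\circ\psi .$$
By construction, the $\Psi$-pullback of the vertical field is horizontal to
first order at $z_0$.

Let $D$ be the closed square of side $\rho$ centered at $z_0$. Put $k_-=mn'$
and $k_+=k+mn$; both are $O(\log(1/\rho))$. The backward iterates of $D$ up
to time $k_-$, and the forward ones up to time $k_+$, follow the homoclinic
orbit and the local invariant manifolds of $\cO_g$. By the choice of $x_0$
and $J^u$, they stay away from the support of $\psi$, and hence from $D$.
Therefore
$$S^-:=g_1^{-k_-}D=L^{-n'}D,\qquad S^+:=g_1^{k_+}D=L^n\Psi(D).$$

The set $S^-$ is a thin rectangle along the $y$-axis. Its vertical sides
project onto a subinterval of $J^s$ of length at least $|J^s|/(2\Sigma)$. On
$D$ we have
$$\partial_x\Psi_1=O(\rho),\qquad\partial_y\Psi_1=b+o(1),\qquad
\partial_x\Psi_2=-1/b+o(1).$$
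So $L^n\Psi$ sends each vertical segment of $D$ to a graph over a subinterval
of $J^u$ of length at least $|J^u|/(3\Sigma)$. The parametrization has
distortion $1+o(1)$, and the graph is $o(1)$-close to the $x$-axis in $C^1$.

By \eqref{scales}, the width of $S^-$ in the chart is at most $K\rho^2$, and
so is the vertical width of $S^+$. The chart preserves area, and its speed
along the axes is that of $\gamma^u_g$ and $\gamma^s_g$. So it changes these
widths by a factor at most $K$. We conclude:
\begin{enumerate}
\item[($*$)] in $M$, the sets $S^-$ and $S^+$ lie within distance $K\rho^2$
of curves that are $C^1$-close to arcs of $\gamma^s_f$ and $\gamma^u_f$,
respectively.
\end{enumerate}

Let $D^+$ be the set of $z\in D$ such that $g_1^{k_+}z$ lies on a good stable
leaf of $g_1$. Let $D^-$ be the set of $z\in D$ such that $g_1^{-k_-}z$ lies
on a good unstable leaf. Applying Lemma \ref{leaves}(b) to the images of the
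vertical segments of $D$ gives
\begin{equation}\label{good}
\mu(D\setminus D^\pm)\le4\Sigma\eta\,\rho^2 .
\end{equation}

\subsection{The two line fields}

Define fields on $D$ by
$$X=(g_1^{k_-})_*\,e^u_{g_1},\qquad Y=(g_1^{-k_+})_*\,e^s_{g_1}.$$
Near $J^u\times\{0\}$, the field $e^s_{g_1}$ is spanned by a vector
$(s(x,y),1)$. Since $g_1\to g$ in $C^\infty$, Lemma \ref{field}(c) shows that
$s$ stays bounded in $C^\beta$. The pullback of this field by $L^n$ is
spanned by
$$\big(\sigma^{-2n}s(\sigma^nx,\sigma^{-n}y),\ 1\big).$$
It differs from the vertical field by $O(\rho^2)$ in $C^0$, by $O(\rho)$ in
$C^1$, and by $O(\rho^{2-\beta})$ in $C^\beta$. In the same way, $X$ differs
from the horizontal field by these amounts. Hence $X$ and $Y$ are bounded in
$C^\beta$ on $D$, and
\begin{equation}\label{center}
|X-Y|=O(\rho^2),\qquad|DX-DY|=O(\rho)\qquad\text{at }z_0 .
\end{equation}

Recall that $k_\pm=O(\log(1/\rho))$. By the definition of good leaves and
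\eqref{contr}, there is $C_\rho=\rho^{-O(1)}$ such that, for $z\in D^\pm$ and
$j\ge0$,
\begin{equation}\label{growth}
\begin{gathered}
C_\rho^{-1}e^{(\lambda-\eps_*)j}\le\|D(g_1^{\pm j})_z\|
\le C_\rho e^{(\lambda+\eps_*)j},\\
|D(g_1^{\pm j})_z\,v|\le C_\rho e^{-(\lambda-3\eps_*)j}.
\end{gathered}
\end{equation}
Here $v$ is a unit vector in $Y(z)$ for the sign $+$, and in $X(z)$ for the
sign $-$.

\subsection{Return times}

\begin{lemma}\label{returns}
There is $c_1>0$, independent of $\mathscr U$, $g$ and $\rho$, such that the
following holds for small $\rho$, with $N=\lfloor c_1\rho^{-2}\rfloor$. The
points of $D$ that return to $D$ under $g_1$ within $N$ steps have area at
most $13\Sigma\eta\,\rho^2$. The same is true for $g_1^{-1}$.
\end{lemma}

\begin{proof}
The second claim follows from the first by preservation of area. Let
$j=j(z)\le N$ be the first return time of $z$; we have seen that $j>k_+$. The
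first return map is injective and preserves area. So, by \eqref{good}, the
points with $g_1^jz\notin D^-$ have area at most $4\Sigma\eta\rho^2$. We
split the others into two cases, using an integer $l_0$ to be chosen
independently of $\rho$.

\emph{Early returns: $j\le k_++k_-+l_0$.} For some $0\le i\le l_0$, the point
$g_1^{i}(g_1^{k_+}z)$ belongs to
$\mathcal T=\bigcup_{l=0}^{k_-}g_1^{-l}D$. As $\rho\to0$, the set
$\mathcal T$ accumulates only on a compact set $F\subset W^s(\cO_g)$, namely
the local stable manifolds of $\cO_g$ together with the backward orbit of
$(x_0,0)$.

Consider the compact set of $x\in J^u$ such that $g^i\gamma^u_g(x)\in F$ for
some $i\le l_0$. For these $x$, the point $\gamma^u_g(x)$ is not on a good
stable leaf of $g$. So this set has measure at most $\eta|J^u|$, and a small
neighborhood of it has measure at most $2\eta|J^u|$. For small $\rho$, the
first coordinate of $g_1^{k_+}z$ lies in that neighborhood. Hence the early
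returns have area at most $8\Sigma\eta\rho^2$.

\emph{Late returns: $j=k_++k_-+l$ with $l_0<l\le N$.} The point
$g_1^{j-k_-}z$ belongs to the set $E_l$ of points of $S^-\cap g_1^lS^+$ lying
on good unstable leaves. Let $\widehat E_l$ be the union of the good unstable
leaves that meet $E_l$. By ($*$) and uniform transversality, each leaf meets
$S^-$ in a set of length at most $K\rho^2$. All the leaves have the same
length, so Fubini's theorem in the flow box gives
$$\mu(E_l)\le K\rho^2\mu(\widehat E_l).$$
By \eqref{contr}, $g_1^{-l}$ shrinks each good unstable leaf to length at
most $Ke^{-\lambda l/2}$. So $g_1^{-l}\widehat E_l$ lies within this distance
of $S^+$, and ($*$) gives
$\mu(\widehat E_l)\le K(\rho^2+e^{-\lambda l/2})$. The late returns therefore
have area at most
$$\sum_{l_0<l\le N}\mu(E_l)\le K\rho^2\big(c_1+e^{-\lambda l_0/2}\big).$$
This is at most $\Sigma\eta\rho^2$ if $l_0$ is large and $c_1$ is small, in
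terms of $K$, $\lambda$ and $\Sigma\eta$ only.
\end{proof}

\subsection{Construction of $\tilde g$}

By \eqref{center}, Lemma \ref{lusin} applies to $X$ and $Y$, with a constant
$B$ independent of $\rho$. Apply it with $\kappa=e^{-2\lambda N}$, and put
$$\tilde g=g_1\circ\phi .$$
Since $\beta+1-r>0$, we have $\tilde g\to g$ in $C^r$. So
$\tilde g\in\mathscr U$ for small $\rho$.

Let $G$ be the set of $z\in D'\cap D^-$ such that $\phi z\in D^+$ and
$$g_1^{-i}z\notin D,\qquad g_1^{i}(\phi z)\notin D\qquad(1\le i\le N).$$
By \eqref{good} and Lemma \ref{returns},
$\mu(G)\ge(1-35\Sigma\eta)\rho^2\ge\rho^2/2$.

\subsection{Estimation of the growth}

Take $z\in G$ and $N/2\le j\le N$, and put $y=g_1^{-j}z$. During its first
$2j$ steps, the $\tilde g$-orbit of $y$ is affected by $\phi$ only at $z$.
Hence
$$D\tilde g^{\,j}_y=A,\qquad D\tilde g^{\,2j}_y=A'\,D\phi_z\,A,$$
where $A=D(g_1^j)_y$ and $A'=D(g_1^j)_{\phi z}$. Note that
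$\|A\|=\|A^{-1}\|$, and that $A^{-1}=D(g_1^{-j})_z$.

Let $u$ be a unit vector in $X(z)$. For any unit vector $v$, the component of
$Av$ orthogonal to $u$ has length
$|\omega(u,Av)|=|\omega(A^{-1}u,v)|\le|A^{-1}u|$. Consequently
$$\|A'D\phi_zA\|\le\|A\|\,|A'D\phi_zu|+|A^{-1}u|\,\|A'D\phi_z\| .$$
The vector $D\phi_zu$ has length $O(1)$, and makes an angle $O(\kappa)$ with
$Y(\phi z)$. So \eqref{growth} gives
$|A'D\phi_zu|=O(C_\rho e^{-(\lambda-3\eps_*)j})$, and then
$$\|D\tilde g^{\,j}_y\|\ge C_\rho^{-1}e^{(\lambda-\eps_*)j},\qquad
\|D\tilde g^{\,2j}_y\|=O\big(C_\rho^2\,e^{4\eps_*j}\big).$$
Now $\log C_\rho=O(\log(1/\rho))=o(j)$ and $\eps_*<\lambda/20$. So, for small
$\rho$, we have $j\ge n_0$ and both inequalities of Proposition \ref{key}
hold at $y$.

Finally, the sets $g_1^{-j}G$ with $N/2\le j\le N$ are pairwise disjoint,
because points of $G$ do not return to $D$ within $N$ backward steps. Their
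union has area at least
$$\frac N2\cdot\frac{\rho^2}2\ge\frac{c_1}5 .$$
The constant $c_0=c_1/5$ does not depend on $\mathscr U$ or $n_0$. This
proves Proposition \ref{key}.\qed

\end{document}
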